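# When is Berger–Tung coding sum-rate optimal for Gaussian sources?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Separate encoders observe jointly Gaussian sources, and one decoder reproduces each source under a quadratic constraint. For two scalar sources, Berger–Tung coding is optimal. We determine exactly the numbers and dimensions of sources for which it is always sum-rate optimal. It remains optimal for one scalar and one vector source. It fails for two vector sources and for three scalar sources, even with arbitrary auxiliary variables, time sharing, and any fixed number of letters. The vector counterexamples can be written using a joint unitary triangularization of the two terminals.

## 1. Problem and results

Logarithms are natural. Let $X=(X_1,\dots,X_L)\sim\mathcal N(0,K)$, where $X_i\in\mathbb R^{m_i}$ and $K\succ0$. Terminal $i$ encodes i.i.d. copies of $X_i$. The decoder must reproduce $X_i$ with time-averaged error matrix at most $D_i\succ0$. Let $R^*(K,D)$ be the least asymptotically achievable sum rate.

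Write $X^n=(X(1),\dots,X(n))$ and
$$\operatorname{cov}(X^n|U)=\frac1n\sum_t\mathbb E\operatorname{Cov}(X(t)\mid U).$$

An *$n$-letter test channel* is a tuple $U=(Q,U_1,\dots,U_L)$ in which $Q$ is independent of $X^n$ and, given $Q$, the $U_i$ are produced from the $X_i^n$ by independent channels. The $n$-letter Berger–Tung sum rate [1] is
$$R_n(K,D)=\inf\Big\{\tfrac1n I(X^n;U):\ \operatorname{cov}(X^n|U)_{ii}\preceq D_i\text{ for all }i\Big\}.$$
Single-letter Gaussian test channels give
$$R_G(K,D)=\min\Big\{\tfrac12\log\det(I+KB):\ B=\textstyle\bigoplus_iB_i\succeq0,\ \big((K^{-1}+B)^{-1}\big)_{ii}\preceq D_i\Big\}.$$
We have $R^*\le R_n\le R_G$. The question is whether equality holds.

### Previous results

Equality $R^*=R_G$ is classical for $L=1$. It was also known in the following cases:

- Two scalar sources, by Wagner, Tavildar and Viswanath [4], completing work of Oohama [3].
- Any number of scalar sources, under symmetry [4] or under the sufficient conditions of Wang, Chen and Wu [5] and Yang, Zhang and Xiong [6].
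- Vector sources at high resolution or under weak dependence, by Wang and Chen [7].
- Two vector sources of which only one is reproduced, by Rahman and Wagner [9].

For one scalar and one vector source, both reproduced, [8] gives a partially tight outer bound. See [10] for a recent account of the area.

Berger–Tung coding was known to be suboptimal in other settings. Lattice codes can beat Gaussian test channels when the decoder wants a linear combination of different terminals' sources [12]. For discrete sources with common or nearly common components, the single-letter bound can fail [13, 14]. These results do not decide the question above.

### New results

**Theorem 1.** Fix $L\ge2$ and the dimensions $m_1,\dots,m_L$.

**(a)** If $L=2$ and $\min(m_1,m_2)=1$, then $R^*(K,D)=R_G(K,D)$ for all $K$ and $D$.

**(b)** In every other case, and for every $n$, there are $K\succ0$ and $D$ such that
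$$R^*(K,D)<R_n(K,D)\le R_G(K,D).$$
The strict inequality persists if the test channel is only required to have total mean squared error at most $\sum_i\operatorname{tr}D_i$.

To measure the gap, fix $\mu>0$ and define
$$\text{cost}=2\times(\text{sum rate})+\mu\times(\text{total mean squared error}).$$
Let $\mathcal L^*$, $\mathcal L_n$ and $\mathcal L_{\rm cen}$ be its infima over distributed codes, over $n$-letter test channels, and over centralized codes, respectively.

Consider invertible $m\times m$ matrices $A_1,A_2$ with the following property.

> **(T)** The largest eigenvalue of $A_1^TA_1+A_2^TA_2$ is simple, and its eigenvector is not an eigenvector of $A_1^TA_1$.

For $m\ge2$, almost every pair satisfies (T). For $m=2$, it says exactly that there is no joint diagonalization $A_i=O_i\Delta_iV^T$ with $O_1,O_2,V$ orthogonal.

**Theorem 2.** Assume (T), and let $G$ be standard normal in $\mathbb R^m$. There are constants $\mu,c,C>0$ and nondegenerate Gaussian pairs $X^{\epsilon,\delta}$, converging in law to $(A_1G,A_2G)$ as $\epsilon,\delta\to0$, with the following property. For every $n$, all $\epsilon<\epsilon_0(n)$ and all $\delta<\delta_0(n,\epsilon)$,
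$$\mathcal L_n-\mathcal L^*\ge\frac{c\,\epsilon^2}{\log(1/\epsilon)},\qquad \mathcal L_n-\mathcal L_{\rm cen}\le C\epsilon^2 .$$

The gap is small in absolute terms, but it is within a logarithmic factor of the whole benefit of centralized encoding. We do not determine $R^*$ in case (b), and part (a) concerns the sum rate rather than the full rate region.

### Method and credit

Khina, Kochman and Erez [2] replaced diagonalization by a joint triangularization $A_i=O_iT_iV^T$. Accepting off-diagonal interference allows them to choose $V$ so that the same scalar codes serve two links.

Our two vector sources can be written in the same form. We choose $V$ so that both can run the same quantizer on the first layer, and so that their interference terms are opposite. The interference, which [2] cancels, is here the source of the gain. We do not need their majorization theorem.

Three ideas are borrowed. Identical finite-length quantizers on nearly common components come from [13, 14]. Extracting a difference by modular arithmetic comes from [11, 12]. Part (a) uses the converse framework of [5], with a new matrix lemma that makes it tight.

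## 2. The sources

Let $S,Y\in\mathbb R$ and $F\in\mathbb R^p$ be independent and standard normal. Put $\xi=(S,F,Y)$ and $\zeta=(F,Y)$. With $e_1$ the first coordinate vector, set
$$Z_1=F+\epsilon Ye_1,\qquad Z_2=F-\epsilon Ye_1,\qquad Z_3=Y+\epsilon S .$$

Call a family $X=X^{\epsilon,\delta}$, jointly Gaussian with $\xi$, *admissible* for the weight $\mu$ if the following hold for each small $\epsilon>0$.

**(A1)** As $\delta\to0$, $X\to A\xi$ in $L^2$ for a matrix $A$. The matrix $M=\mu A^TA$ satisfies
$$\xi^TM\xi=aS^2+2b\epsilon SY+\zeta^TN\zeta,\qquad 0\preceq N\preceq\nu I. \tag{1}$$
Here $b>0$ and $\nu<1$ are fixed, and $a$ tends to a finite limit greater than $1$ as $\epsilon\to0$.

**(A2)** The variables $X_1$, $X_2$ and $(X_3,\dots,X_L)$ are outputs of independent channels with inputs $(S,Z_1)$, $(S,Z_2)$ and $Z_3$, respectively. The third output is empty if $L=2$.

**(A3)** For $i=1,2$ there are linear functions $S_i,Y_i$ of $X_i$ such that $Y_1-Y_2=Y$, and $S_i\to S$ in $L^2$ as $\delta\to0$.

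### Two vector terminals

Assume (T). Let $\lambda_1>\lambda_2$ be the two largest eigenvalues of $A_1^TA_1+A_2^TA_2$, and let $v_1$ be a unit eigenvector for $\lambda_1$. By (T), there are a unit vector $v_2\perp v_1$ and a number $\tau>0$ with
$$A_1^TA_1v_1=\sigma_1v_1+\tau v_2,\qquad A_2^TA_2v_1=\sigma_2v_1-\tau v_2,\qquad \sigma_1+\sigma_2=\lambda_1.$$

Complete $v_1,v_2$ to an orthogonal matrix $V$. QR decompositions of $A_1V$ and $A_2V$ give a joint triangularization $A_i=O_iT_iV^T$ with
$$T_i^TT_i=\begin{pmatrix}\sigma_i&\pm\tau e_1^T\\ \pm\tau e_1&P_i\end{pmatrix},\qquad P_1+P_2\preceq\lambda_2I .$$
The sign is $+$ for $i=1$ and $-$ for $i=2$.

Take $p=m-1$ and
$$X_i=O_iT_i\left[\binom{S}{Z_i}+\delta\omega_i\right].$$
The second coordinates of $\omega_1,\omega_2$ are zero, and their other coordinates are new independent standard normals. Inside the brackets, the $m$ pairs of corresponding coordinates are independent and each pair is nondegenerate. Hence $K\succ0$.

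At $\delta=0$,
$$|X_1|^2+|X_2|^2=\lambda_1S^2+4\tau\epsilon SY+Z_1^TP_1Z_1+Z_2^TP_2Z_2 .$$
Choose $\mu$ and $\nu$ with $\mu\lambda_2<\nu<1<\mu\lambda_1$. Then (A1) holds for small $\epsilon$, with $a=\mu\lambda_1$ and $b=2\mu\tau$. Condition (A2) is immediate. For (A3), let $S_i$ be the first coordinate of $(O_iT_i)^{-1}X_i$, and let $Y_i$ be its second coordinate divided by $2\epsilon$.

A concrete choice is $\mu=1$ and
$$A_i=T_i=\begin{pmatrix}1&\pm1/3\\0&1/3\end{pmatrix}.$$

### Three scalar terminals

A third terminal can supply the same cross term. Take $p=1$, $\mu=1$ and
$$X_1=S+\delta Z_1,\qquad X_2=S+\delta Z_2,\qquad X_3=Z_3/2 .$$
The map $\xi\mapsto X$ is invertible, so $K\succ0$. The family is admissible with
$$a=2+\epsilon^2/4,\qquad b=\nu=1/4,\qquad S_i=X_i,\qquad Y_i=X_i/(2\delta\epsilon).$$

### Reduction to two estimates

Appending independent $\mathcal N(0,\delta^2)$ coordinates, at existing or new terminals, preserves admissibility and nondegeneracy. The two constructions therefore cover every case in Theorem 1(b).

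Put
$$\mathcal L_0=1+\log a+\operatorname{tr}N.$$
This is the limiting cost of the test channel in which terminal 1 outputs $\sqrt{a-1}\,S_1$ plus standard Gaussian noise and the others are silent. Thus $\limsup_{\delta\to0}\mathcal L_n\le\mathcal L_0$.

**Proposition 3.** For every admissible family there is $c>0$ such that, for small $\epsilon$,
$$\limsup_{\delta\to0}\mathcal L^*\le\mathcal L_0-\frac{c\,\epsilon^2}{\log(1/\epsilon)}.$$

**Proposition 4.** For every admissible family and every $n$ there is $C_n$ such that, for small $\epsilon$,
$$\liminf_{\delta\to0}\mathcal L_n\ge\mathcal L_0-C_n\epsilon^3\log(1/\epsilon),\qquad \liminf_{\delta\to0}\mathcal L_{\rm cen}\ge\mathcal L_0-\frac{b^2\epsilon^2}{1-\nu}.$$

These estimates give Theorem 2. For Theorem 1(b), choose $\epsilon$ and then $\delta$ so that $\mathcal L^*<\mathcal L_n$. Take a code of cost less than $\mathcal L_n$, with sum rate $R$ and error matrices $D_i$. These matrices are positive definite because $R$ is finite. Every $n$-letter test channel with total error at most $\sum_i\operatorname{tr}D_i$ has rate at least
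$$\tfrac12\Big(\mathcal L_n-\mu\sum_i\operatorname{tr}D_i\Big)>R .$$

It remains to prove the two propositions and Theorem 1(a).

## 3. The code: proof of Proposition 3

Because of the cross term in (1), the decoder benefits from a description of $S$ tilted slightly toward $Y$. Terminals 1 and 2 will compute the same list of descriptions of $S$, and each will select part of the list. Slepian–Wolf coding pays only once for an item that both select. We arrange that the union of the two selections is biased toward $Y$. All other terminals are silent.

We use the strong functional representation lemma of Li and El Gamal [15]:

> If $I(S;C)<\infty$, one can write $C=\varphi(S,\Omega)$ with $\Omega$ independent of $S$, with $C$ discrete given $\Omega$, and with $I(S;\Omega|C)\le\log_2(I(S;C)+1)+4$, where information is measured in bits.

Fix an integer $k\ge2$, and put
$$\ell=k^2,\qquad \gamma=\frac{4(a-1)}{3k}.$$
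In this section, source symbols denote blocks of length $\ell$. Implied constants do not depend on $k$, $\epsilon$ or $\delta$. Until Step 5, we let both terminals know $S$ exactly and share randomness.

**Step 1: common descriptions.** Apply the lemma to the channel $S\mapsto\sqrt\gamma\,S+\mathcal N(0,I_\ell)$. Using independent copies $\Omega=(\Omega_1,\dots,\Omega_k)$, both terminals compute $C_j=\varphi(S,\Omega_j)$.

Given $S$, the pairs $(C_j,\Omega_j)$ are independent and $C_j\sim\mathcal N(\sqrt\gamma S,I_\ell)$. Since $I(S;C_j)=O(k)$,
$$I(S;\Omega_j|C_j)=O(\log k). \tag{2}$$

Both terminals also compute the QR decomposition
$$C_j=\sum_{i\le j}r_{ij}\theta_i,$$
with $\theta_1,\dots,\theta_k$ orthonormal and $r_{jj}>0$.

**Step 2: selection.** Let $\Phi_1,\dots,\Phi_k$ be shared independent uniform phases. Using independent private coins, terminal 1 draws bits $\alpha_j$ and terminal 2 draws bits $\beta_j$, with
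$$\Pr(\alpha_j=0)=\frac{1+\cos(\langle\theta_j,Y_1\rangle+\Phi_j)}2,\qquad \Pr(\beta_j=0)=\frac{1+\sin(\langle\theta_j,Y_2\rangle+\Phi_j)}2 .$$
The messages are $U_1=(\alpha_j,\alpha_jC_j)_{j\le k}$ and $U_2=(\beta_j,\beta_jC_j)_{j\le k}$. Put $g_j=\max(\alpha_j,\beta_j)$ and $\eta_j=\langle\theta_j,Y\rangle$.

Condition on the sources and $\Omega$, and average over the phases. The pairs $(\alpha_j,\beta_j)$ are then independent and each bit is fair. Since $Y_1-Y_2=Y$,
$$\Pr(g_j=1\mid\text{sources},\Omega)=\tfrac34+\tfrac18\sin\eta_j .$$
In particular, the law of $(\xi,\Omega,U_1,U_2)$ does not depend on $\delta$.

Given $(S,F,\Omega)$, orthonormality makes the $\eta_j$ i.i.d. standard normal. So the pairs $(\eta_j,g_j)$ are i.i.d. and independent of $(S,F,\Omega)$. They satisfy
$$\mathbb Eg_j=\frac34,\qquad \mathbb E[g_j\eta_j]=\frac1{8\sqrt e}. \tag{3}$$

**Step 3: rate.** For a fixed set $\mathcal A\subseteq\{1,\dots,k\}$,
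$$H(C_{\mathcal A}|\Omega_{\mathcal A})=I(S;C_{\mathcal A})+I(S;\Omega_{\mathcal A}|C_{\mathcal A})\le\frac\ell2\log(1+|\mathcal A|\gamma)+\sum_{j\in\mathcal A}I(S;\Omega_j|C_j).$$
The inequality uses the chain rule and the conditional independence in Step 1.

The messages are determined by the $2k$ bits and the descriptions indexed by $\{j:g_j=1\}$. This set is independent of $(S,\Omega)$ and has mean size $3k/4$. Jensen's inequality and (2) give
$$\frac2\ell H(U_1,U_2|\Omega)\le\log a+O\Big(\frac{\log k}k\Big). \tag{4}$$

**Step 4: distortion.** The decoder forms $B=k^{-1/2}\sum_jg_jC_j$. Let
$$\sigma^2=\frac1\ell\,\mathbb E|B|^2,\qquad v=(v_S,v_F,v_Y)=\frac1\ell\sum_t\mathbb E[B(t)\xi(t)].$$
The independence in Step 2 gives
$$\sigma^2=\tfrac34(1+\gamma)+\tfrac9{16}(k-1)\gamma=\tfrac34a+\tfrac3{16}\gamma,\qquad v_S=\sqrt{\tfrac34(a-1)},\qquad v_F=0 .$$

Next, $\langle C_j,Y\rangle=\sum_{i\le j}r_{ij}\eta_i$. By (3) and independence, only the diagonal term contributes:
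$$\mathbb E[g_j\langle C_j,Y\rangle]=\frac{\mathbb Er_{jj}}{8\sqrt e}.$$
Given $S,C_1,\dots,C_{j-1}$, the number $r_{jj}$ is the norm of a shifted standard Gaussian vector of dimension $d=\ell-j+1\ge\ell/2$. Using $|x|\ge\|x\|_1/\sqrt d$, we get $\mathbb Er_{jj}\ge\sqrt{2d/\pi}\ge\sqrt{\ell/\pi}$. Hence
$$v_Y\ge\frac1{8\sqrt{\pi ek}}.$$

The estimate $\hat\xi(t)=vB(t)/\sigma^2$ has average error matrix $I-vv^T/\sigma^2$. By (1), its $M$-weighted error is at most
$$\operatorname{tr}M-\frac{av_S^2+2b\epsilon v_Sv_Y}{\sigma^2}\le1+\operatorname{tr}N+O(1/k)-\frac{c_1\epsilon}{\sqrt k}$$
for a constant $c_1>0$. Adding (4) bounds the cost by
$$\mathcal L_0+C_1\frac{\log k}k-\frac{c_1\epsilon}{\sqrt k}. \tag{5}$$

Take $k=\lceil\Lambda^2\epsilon^{-2}\log^2(1/\epsilon)\rceil$ with $\Lambda=12C_1/c_1$. For small $\epsilon$ we have $\log k\le3\log(1/\epsilon)$, and (5) is at most
$$\mathcal L_0-\frac{c_1\epsilon^2}{4\Lambda\log(1/\epsilon)}.$$

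**Step 5: an actual code.** Keep $\epsilon$ and $k$ fixed. Fix a value of $\Omega$ whose cost is at most the average. The messages now take countably many values.

For each message, merge all but finitely many values into one. This does not increase the joint entropy. By martingale convergence, it increases the minimum mean squared error by as little as we wish. Fix the resulting conditional-mean decoder $\hat\xi$, and output $A\hat\xi$. None of these choices depends on $\delta$.

Now let terminal $i$ use $S_i$ in place of $S$. As $\delta\to0$, $S_i\to S$ in probability, and their Gaussian laws converge in total variation. For any countably valued Borel map $f$, this implies
$$\Pr(f(S_i)\ne f(S))\to0.$$
To see this, approximate the indicator of each level set of $f$ by bounded continuous functions in $L^1$ of the law of $S$.

With the same phases and coins, the real and ideal messages therefore agree with probability tending to one. Their alphabets are fixed and finite, so the entropy converges. By (A1), the distortion converges too.

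Finally, fix the phases and coins at values whose cost is at most the average. This is possible because conditioning does not increase entropy. Each message is now a deterministic finite-valued function of its terminal's block.

Slepian–Wolf coding over many blocks conveys both messages at any sum rate above $H(U_1,U_2)/\ell$. The reproductions are bounded, so decoding errors add vanishing distortion. ∎

## 4. Test channels: proof of Proposition 4

We use Pinsker's inequality and two standard facts.

**(G1)** For a standard normal vector $G$, $\ \mathbb E|\mathbb E[G|U]|^2\le2I(G;U)$.

**(G2)** Suppose $(G(t),G'(t))$ are i.i.d. Gaussian pairs with correlation $\rho$, and $G^n-G'^n-U$ is a Markov chain. Then $I(G^n;U)\le\rho^2I(G'^n;U)$.

The first follows from $D(P\|\mathcal N(0,I))\ge\frac12|\text{mean}(P)|^2$. The second follows from the conditional entropy power inequality and convexity:
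$$e^{-2I(G^n;U)/n}\ge1-\rho^2+\rho^2e^{-2I(G'^n;U)/n}\ge e^{-2\rho^2I(G'^n;U)/n}.$$

### An initial bound

We have $I(X^n;U)\ge I(\xi^n;U)$. By (A1), replacing $X$ by $A\xi$ changes the mean squared error by $o(1)$ as $\delta\to0$, uniformly in $U$. So it suffices to bound
$$\mathcal L(U)=\tfrac2nI(\xi^n;U)+\operatorname{tr}\big(M\operatorname{cov}(\xi^n|U)\big).$$

Define
$$\Delta=S^n-\mathbb E[S^n|U],\qquad J=I(\zeta^n;U|S^n),\qquad \chi=\mathbb E\langle\Delta,Y^n\rangle .$$
Let $\kappa\ge0$ be the mean divergence of the law of $\Delta$ given $U$ from $\mathcal N(0,a^{-1}I)$. Explicitly,
$$\kappa=I(S^n;U)+\tfrac a2\mathbb E|\Delta|^2-\tfrac n2(1+\log a).$$

By (G1),
$$\mathbb E|\mathbb E[\zeta^n|U]|^2\le\mathbb E|\mathbb E[\zeta^n|S^n,U]|^2\le2J. \tag{6}$$
Also, $\Delta$ is a function of $(S^n,U)$ with $\mathbb E|\Delta|^2\le n$. Together with (1), these facts give
$$n(\mathcal L(U)-\mathcal L_0)\ge2\kappa+2(1-\nu)J+2b\epsilon\chi,\qquad |\chi|\le\sqrt{2nJ}. \tag{7}$$

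Minimizing over $J$ gives $\mathcal L(U)\ge\mathcal L_0-b^2\epsilon^2/(1-\nu)$. We have not yet used separate encoding, so this proves the centralized bound.

Now let $U$ be an $n$-letter test channel. The cost is an average over $Q$, so we may take $Q$ constant. By quantization and martingale convergence, we may take the $U_i$ finite-valued. Group $U_3,\dots,U_L$ into one variable, called $U_3$, which is constant if $L=2$. Implied constants below may depend on $n$, but not on $\epsilon$, $\delta$ or $U$.

We may assume $\mathcal L(U)\le\mathcal L_0$. Then (7) gives
$$J=O(\epsilon^2),\qquad \kappa=O(\epsilon^2). \tag{8}$$
Put $T=4\sqrt{\log(1/\epsilon)}$. By (7), it is enough to show, for each $t$, that
$$\big|\mathbb E[\Delta(t)Y(t)]\big|=O(T^2\epsilon^2). \tag{9}$$

### Step 1: the error has small tails

Let $\phi$ be $\Delta(t)$ clipped to $[-T,T]$. It is a function of $(S^n,U)$.

Put $f(x)=\frac a4(|x|-T)_+^2$. For $G\sim\mathcal N(0,1/a)$,
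$$\mathbb Ee^{f(G)}\le1+\mathbb E\big[e^{aG^2/4};|G|>T\big]\le1+2\sqrt2\,e^{-aT^2/4}=1+O(\epsilon^4).$$
The Donsker–Varadhan inequality, applied given $U$, yields $\mathbb Ef(\Delta(t))\le\kappa+O(\epsilon^4)$. Hence
$$\|\Delta(t)-\phi\|_2=O(\epsilon). \tag{10}$$

### Step 2: terminals 1 and 2 nearly decouple from $Y$

Let $P$ be the law of $(S^n,Y^n,U)$, and define
$$\tilde P(ds,dy,u)=P(ds,dy,u_3)\,P(u_1|s)\,P(u_2|s).$$
We claim that
$$\|P-\tilde P\|_1=O(\epsilon^2). \tag{11}$$
A direct use of Pinsker's inequality would give only $O(\epsilon)$. The improvement comes from the product form of the test channel.

For $i=1,2$, write $P(u_i|s,z_i)=\bar p_i+r_i$, where $\bar p_i=P(u_i|s)$. By (A2), $(U_1,U_2)$ is independent of $U_3$ given $(S^n,Y^n)$, and
$$P(u_1,u_2|s,y)-\bar p_1\bar p_2=\bar p_2\,\mathbb E_Fr_1+\bar p_1\,\mathbb E_Fr_2+\mathbb E_F[r_1r_2].$$

Pinsker's inequality gives $\mathbb E\|r_i\|_1^2\le2I(Z_i^n;U_i|S^n)\le2J$, where the norm sums over $u_i$. By Cauchy–Schwarz, the last term contributes at most $2J$ to (11).

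For the other two terms, note that $\mathbb E_Fr_i=P(u_i|s,y)-P(u_i|s)$. Given $S^n$, the variable $U_i$ depends on $Y^n$ only through the first coordinates of $Z_i^n$. Their squared correlation with $Y$ is $\epsilon^2/(1+\epsilon^2)$. By (G2),
$$I(Y^n;U_i|S^n)\le\epsilon^2J.$$
By Pinsker's inequality, each of these terms contributes at most $\epsilon\sqrt{2J}$. Now (8) proves (11).

### Step 3: terminal 3

Define
$$g=\mathbb E[Y(t)|S^n,U_3],\qquad h=\mathbb E[Z_3(t)|U_3].$$
Both vanish if $L=2$. We claim that
$$\|h\|_2=O(\epsilon),\qquad \mathbb E|g-h|=O(T\epsilon^2). \tag{12}$$

Let $I_3=I(Z_3^n;U_3)$. The chain $S^n-Z_3^n-U_3$ and (G2) give
$$I_3=I(S^n;U_3)+I(Z_3^n;U_3|S^n)\le\frac{\epsilon^2}{1+\epsilon^2}I_3+J .$$
So $I_3=O(\epsilon^2)$, and (G1) gives the first bound in (12).

Let $\mathbb E'$ denote expectation when $S^n$ is made independent of $(Z_3^n,U_3)$. Let $\lambda(s,z)$ be the density of $(S^n,Z_3^n)$ relative to the product of its marginals. A Gaussian integral gives
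$$\mathbb E'(\lambda-1)^2=(1+\epsilon^2)^n-1=O(\epsilon^2).$$

Write the channel to $U_3$ as $p(u|z)=p(u)+r_u(z)$, and put $y=z(t)-\epsilon s(t)$. Let $\mathbb E_z$ integrate over the marginal law of $Z_3^n$. For each $s$,
$$\mathbb E_z[\lambda y]=0,\qquad \mathbb E_z[y\,r_u]=p(u)h(u).$$
Consequently,
$$P(u|s)\big(g(s,u)-h(u)\big)=\mathbb E_z[(\lambda-1)y\,r_u]-h(u)\,\mathbb E_z[(\lambda-1)p(u|z)].$$
Sum the absolute values over $u$ and integrate over $s$. Cauchy–Schwarz gives
$$\mathbb E|g-h|\le O(\epsilon)\Big(\big(\mathbb E'[y^2\|r\|_1^2]\big)^{1/2}+\|h\|_2\Big).$$

Under $\mathbb E'$, the variable $y$ is centered Gaussian with variance $1+2\epsilon^2\le2$. Also $\|r\|_1\le2$ and $\mathbb E'\|r\|_1^2\le2I_3$. Therefore
$$\mathbb E'[y^2\|r\|_1^2]\le2T^2I_3+4\,\mathbb E'[y^2;|y|>T]=O(T^2\epsilon^2).$$
This proves (12).

### Step 4: conclusion

Since $h$ is a function of $U$, we have $\mathbb E[\Delta(t)h]=0$. Thus
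$$\mathbb E[\Delta(t)Y(t)]=\mathbb E[(\Delta(t)-\phi)(Y(t)-h)]+\mathbb E[\phi(g-h)]+\mathbb E[\phi(Y(t)-g)].$$

In the first term, replace $Y(t)$ by $\mathbb E[Y(t)|S^n,U]$. By (6), (8), (10) and (12), this term is $O(\epsilon^2)$. The second term is $O(T^2\epsilon^2)$ by (12).

The third term vanishes under $\tilde P$, for any bounded extension of $\phi$ to values of $U$ that have probability zero under $P$. Moreover, $Y(t)-g$ has the same law under $P$ and $\tilde P$. Clipping it at $\pm2T$ bounds the third term in absolute value by
$$2T^2\|P-\tilde P\|_1+2T\,\mathbb E(|Y(t)-g|-2T)_+ .$$
By Jensen's inequality, the last expectation is at most $2\,\mathbb E(|Y(t)|-T)_+=O(\epsilon^8)$. Together with (11), this proves (9). ∎

## 5. One scalar terminal: proof of Theorem 1(a)

Let $L=2$ and $m_1=1$. Blocks refer to the two terminals. Notation introduced in this section is local to it.

**Lemma 5.** Let $\Gamma\succ0$ and $W=w\oplus W_2\succeq0$, with $w$ a scalar. Suppose both diagonal blocks of $\Gamma-\Gamma W\Gamma$ are positive semidefinite. Then there are a block-diagonal $G$ and a symmetric $\Phi$ with zero diagonal blocks such that
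$$0\prec G\preceq\Gamma,\qquad \Phi\preceq G,\qquad \Phi\preceq\Gamma-\Gamma W\Gamma .$$

*Proof.* The statement is invariant under $\Gamma\mapsto P\Gamma P^T$, $W\mapsto P^{-T}WP^{-1}$ for invertible block-diagonal $P$. So we may assume
$$\Gamma=\begin{pmatrix}1&\rho^T\\ \rho&I\end{pmatrix},\qquad r=|\rho|<1,\qquad d=1-r^2 .$$
Then $\Gamma-\Gamma W\Gamma=\begin{pmatrix}\psi&q^T\\ q&\Psi\end{pmatrix}$, where
$$\psi=1-w-\rho^TW_2\rho,\qquad \Psi=I-W_2-w\rho\rho^T,$$
$$q=(1-w)\rho-W_2\rho=\Psi\rho-wd\rho .$$
Since $\psi\ge0$, we have $w\le1$. With $x=\rho^T\Psi\rho$, direct computation gives
$$x-\psi=d\big(w(1+r^2)-1\big).$$

Let $s=1$ if $x\le\psi$, and let $s=\sqrt{\psi/x}$ otherwise. Set
$$f=q-s\Psi\rho,\qquad \Phi=\begin{pmatrix}0&f^T\\ f&0\end{pmatrix},\qquad \theta=-f^T\rho=wdr^2-(1-s)x .$$
Because $\Psi\succeq0$ and $\psi\ge s^2x$, we have $\Phi\preceq\Gamma-\Gamma W\Gamma$. In particular $\Gamma-\Phi\succeq0$, which means $|\rho-f|\le1$. Equivalently,
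$$|f|^2+2\theta\le d. \tag{13}$$

We claim that either $f=0$ or $\theta>0$. If $s=1$, then $f=-wd\rho$ and the claim is clear. If $s<1$, then $(1-s)x\le(1-s^2)x=x-\psi$, so $\theta\ge d(1-w)$. This is positive unless $w=1$. In that case $\psi\ge0$ forces $\psi=0$ and $W_2\rho=0$, so $s=0$ and $f=q=0$.

If $f=0$, take $G=(1-r)I$. Otherwise put $g=d-\theta$, which is positive by (13), and take
$$G=g\oplus G_2,\qquad G_2=I-\frac{\rho\rho^T}{1-g}.$$
Then $\Gamma-G$ is positive semidefinite of rank one. Since $1-g=r^2+\theta$, we have $G_2^{-1}=I+\rho\rho^T/\theta\succ0$. Finally, (13) gives
$$f^TG_2^{-1}f=|f|^2+\theta\le g,$$
so $\Phi\preceq G$. ∎

### Optimality conditions

The minimum defining $R_G$ is attained, because its sublevel sets are compact. Let $B$ be a minimizer and put $\Gamma_*=(K^{-1}+B)^{-1}$.

Moving $B$ in the direction $I$ strictly improves every semidefinite constraint to first order. This is Robinson's constraint qualification, under which a local minimizer has Lagrange multipliers [16]. Hence there is a block-diagonal $W\succeq0$ such that, for $i=1,2$,
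$$\Psi_i:=(\Gamma_*-\Gamma_*W\Gamma_*)_{ii}\succeq0,\qquad \operatorname{tr}(\Psi_iB_i)=0,\qquad \operatorname{tr}\big(W_i(D_i-(\Gamma_*)_{ii})\big)=0 .$$

Apply Lemma 5 to $\Gamma_*$ and $W$, and set
$$\Xi=G-\Phi,\qquad \Pi=\Gamma_*-\Gamma_*W\Gamma_*-\Phi,\qquad H=G^{-1}-\Gamma_*^{-1}.$$
All three matrices are positive semidefinite. Also $\operatorname{tr}(\Pi B)=\sum_i\operatorname{tr}(\Psi_iB_i)=0$, so $\Pi B=0$.

### The converse

Take a code of sum rate $R$, with messages $U$ and error matrices at most $D_i+\eta I$. Let $Z=H^{1/2}X+\omega$, where $\omega$ is independent standard Gaussian noise. Put
$$\Gamma=\operatorname{cov}(X^n|U),\qquad \Gamma'=\operatorname{cov}(X^n|U,Z^n),\qquad \Lambda=\Gamma_*^{-1}(\Gamma-\Gamma_*)\Gamma_*^{-1}.$$

The precision matrix of $X$ given $Z$ is $K^{-1}+H=G^{-1}-B$, which is block diagonal. So $X_1^n$ and $X_2^n$ are independent given $Z^n$. They remain independent when the separately computed messages are also given. Thus $\Gamma'$ is block diagonal.

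With $\hat X(t)=\mathbb E[X(t)|U]$, consider the estimator
$$\hat X(t)+GH^{1/2}\big(Z(t)-H^{1/2}\hat X(t)\big).$$
Since $I-GH=G\Gamma_*^{-1}$, its average error matrix is $G\Gamma_*^{-1}\Gamma\Gamma_*^{-1}G+GHG=G+G\Lambda G$. Therefore
$$\Gamma'-G\preceq G\Lambda G. \tag{14}$$

We have $nR\ge I(Z^n;U)+I(X^n;U|Z^n)$. The Gaussian maximum-entropy bound gives
$$2R\ge\log\det K-\log\det(I+H^{1/2}\Gamma H^{1/2})-\log\det\Gamma'.$$
The right side is convex in $(\Gamma,\Gamma')$ and equals $2R_G$ at $(\Gamma_*,G)$. Its tangent at that point, computed with the Woodbury identity, yields
$$2(R_G-R)\le\operatorname{tr}\big((\Gamma_*-G)\Lambda\big)+\operatorname{tr}\big(G^{-1}(\Gamma'-G)\big).$$

The matrix $G^{-1}\Xi G^{-1}\succeq0$ has the same diagonal blocks as $G^{-1}$. Since $\Gamma'-G$ is block diagonal, (14) bounds the last term by $\operatorname{tr}(\Xi\Lambda)$. Using $\Gamma_*-G+\Xi=\Gamma_*W\Gamma_*+\Pi$, we obtain
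$$2(R_G-R)\le\operatorname{tr}\big(W(\Gamma-\Gamma_*)\big)+\operatorname{tr}(\Pi\Lambda).$$

By complementary slackness, the first term is at most $\eta\operatorname{tr}W$. For the second, $\Gamma\preceq K$ implies
$$\Lambda\preceq\Gamma_*^{-1}K\Gamma_*^{-1}-\Gamma_*^{-1}=B+BKB .$$
Since $\Pi\succeq0$ and $\Pi B=0$, we get $\operatorname{tr}(\Pi\Lambda)\le0$.

Thus $R\ge R_G-\frac\eta2\operatorname{tr}W$. Letting $\eta\to0$ proves $R^*\ge R_G$. ∎
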